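\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{condition}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathbb K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{\textsc{Brownian Fluctuations of the Number of Nodal Domains for Time-Dependent Random Spherical Harmonics}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the number of level curves of a random spherical harmonic of degree $\ell$ whose coefficients are stationary Gaussian processes. For smooth time dependence, we prove that the increments of the number of nodal domains converge, in finite-dimensional distributions, to a Brownian motion with variance $\frac2\pi\ell^2$ per unit time. This holds on every time scale from $\ell^{-2}$, where the first reconnections occur, to $\ell^{-1+\kappa}$ with $\kappa>0$, where reconnections outnumber the coefficients of the harmonic. The constant is the one predicted by treating saddles as independent, as in the Bogomolny--Schmit model. We also treat all levels $u$ and rough time dependence, which leads to fractional Brownian motion. For $|u|>1$ the Brownian regime ends exactly at time $\ell^{-1}$, where the second chaos takes over; its persistence at $u=0$ is a form of Berry's cancellation. A main ingredient is a power-law bound for four-arm saddles at every level, including the critical one.
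\end{abstract}

\section{Background and notation}

The length of the level curves of random spherical harmonics is well understood. It is governed by the second Wiener chaos at non-zero levels and by the fourth at level zero \cite{Wig,MRW}. Marinucci, Rossi and Vidotto \cite{MRV} let the field depend on time, and described the fluctuations of the length and the levels at which its second chaos cancels.

Much less is known about the \emph{number} of level curves, which is not the integral of a local quantity. Bogomolny and Schmit \cite{BS} predicted that it fluctuates as if the saddles of the field were the independent bonds of a percolation model. This is far from evident, because a harmonic of degree $\ell$ has about $\ell^2$ saddles and only $2\ell+1$ coefficients. Time dependence gives a precise test of the prediction, since the count changes exactly when a critical value crosses the level. We show that the prediction passes this test, constant included, on a wide range of time scales.

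\subsection{Time-dependent random spherical eigenfunctions}

We consider one multipole of an isotropic stationary field on $\mathbb S^2\times\mathbb R$, normalized to unit variance. Let $P_\ell$ be the Legendre polynomial and $\phi$ the standard Gaussian density.

\begin{condition}
The field $Z_\ell$ is centered Gaussian, with
\[
\E[Z_\ell(x,t)Z_\ell(y,s)]=P_\ell(\langle x,y\rangle)\rho(t-s),\qquad 2(1-\rho(t))\sim|t|^{2H}\quad(t\to0),
\]
where $\rho(0)=1$ and $H\in(0,1]$.
\end{condition}

Up to the unit of time, fields that are differentiable in time have $H=1$, while $\rho(t)=e^{-|t|}$ and $\rho(t)=(1+|t|)^{-\beta}$ have $H=1/2$.

\medskip\noindent\textbf{Some conventions.} The level $u\in\mathbb R$ is fixed and $\ell\to\infty$. We write $A\preceq B$ if $A\le C_\eta\ell^\eta B$ for every $\eta>0$. A number is \emph{negligible} if it is $O(\ell^{-p})$ for every $p$. An event is negligible if its measure is, and a random variable if all its moments are. All quantities below have moments of polynomial size, so negligible events can be discarded. We write $X[q]$ for the $q$-th chaotic component of $X$, and $X_{\le q}$, $X_{>q}$ for the corresponding sums.

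\section{Main Results}

\subsection{The counting process}

Let $\cN_u(t)$ be the number of connected components of $\{Z_\ell(\cdot,t)=u\}$. The number of nodal domains is $\cN_0(t)+1$. By isotropy, the first chaos of $\cN_u(t)$ vanishes and
\begin{equation}\label{chaos2}
\cN_u(t)[2]=\frac{\alpha_\ell(u)\ell^2}{8\pi}\int_{\mathbb S^2}\big(Z_\ell(x,t)^2-1\big)\,dx
\end{equation}
for some number $\alpha_\ell(u)$. We will see that $\alpha_\ell(u)$ is bounded and that
\begin{equation}\label{alpha}
\alpha_\ell(0)=0,\qquad \liminf_{\ell\to\infty}\alpha_\ell(u)\ge|u|(u^2-1)\phi(u).
\end{equation}
Put $\mu=2$ if $\ell$ is even or $u=0$, in which case the level set is antipodally symmetric, and $\mu=1$ otherwise. Set
\[
\Pi(u)=\phi(u)\big(u^2-1+2e^{-u^2}\big),\qquad v(u)=\mu\sqrt{2/\pi}\,\Pi(u).
\]
The function $\ell^2\Pi$ is the asymptotic density of critical values \cite{CMW}.

\subsection{Statement of main results}

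Let $\kappa=10^{-7}$, and let $\mathbf B^H$ denote standard fractional Brownian motion. In particular $\mathbf B^1(t)$ is $t$ times a standard Gaussian variable.

\begin{theorem}\label{nodal}
Let $H=1$, $\ell^2\tau_\ell\to\infty$ and $\tau_\ell\le\ell^{-1+\kappa}$. Then
\[
\frac{\cN_0(\tau_\ell t)-\cN_0(0)}{\ell\sqrt{\tau_\ell}}\ \longrightarrow\ \sqrt{\frac2\pi}\;\mathbf B^{1/2}(t)
\]
in finite-dimensional distributions, and the covariances converge.
\end{theorem}

By the Kac--Rice formula, antipodal pairs of reconnections occur at rate $\ell^2/2\pi$. The limit is thus the one obtained if each pair changed the count by $\pm2$ according to an independent fair coin. Theorem \ref{nodal} is the case $u=0$, $H=1$ of the following result.

\begin{theorem}\label{main}
Suppose that $\zeta=\tau_\ell^H$ satisfies $\ell^2\zeta\to\infty$ and $\zeta\le\ell^{-1+\kappa}$. Let
\[
Y_\ell(t)=\frac{\sqrt{2\ell+1}}{8\pi\zeta}\int_{\mathbb S^2}\big(Z_\ell(x,\tau_\ell t)^2-Z_\ell(x,0)^2\big)\,dx,
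\]
and define $X_\ell$ by
\begin{equation}\label{split}
\cN_u(\tau_\ell t)-\cN_u(0)=\ell\sqrt{v(u)\zeta}\;X_\ell(t)+\frac{\alpha_\ell(u)\ell^2\zeta}{\sqrt{2\ell+1}}\;Y_\ell(t).
\end{equation}
Then $(X_\ell,Y_\ell)$ converges, in finite-dimensional distributions and in covariance, to a pair of independent processes $(\mathbf B^{H/2},\mathbf B^H)$. Moreover, $X_\ell$ is asymptotically independent of any standardized polynomials of bounded degree in the field at times $\tau_\ell t_1,\dots,\tau_\ell t_k$, with the $t_i$ fixed.
\end{theorem}

The ratio of the two terms in \eqref{split} has order $\alpha_\ell(u)\sqrt{\ell\zeta}$, which gives two regimes.

\begin{enumerate}
\item \textbf{Below the crossover.} If $\ell\zeta\to0$, the limit is $\mathbf B^{H/2}$ at every level, and no single chaos contributes to it.
\item \textbf{Above the crossover.} If $\ell\zeta\to\infty$ and $|u|>1$, then by \eqref{alpha} the increments are asymptotically fully correlated with those of the $L^2$-norm, and the limit is $\mathbf B^H$. At $u=0$ this term cancels and the limit remains $\mathbf B^{H/2}$.
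\end{enumerate}

\begin{remark}
\textup{We have not optimized $\kappa$, and we expect Theorem \ref{nodal} to hold up to $\tau_\ell=o(1/\log\ell)$. We do not prove tightness in path space, nor a central limit theorem for $\cN_0$ at a single time.}
\end{remark}

\subsection{Structure of the paper}

Section \ref{disc} relates the results to earlier work. In Section \ref{grad} we write the gradient of the smoothed count as a signed integral over singular points. Section \ref{arms} shows that most signs are determined locally, and Section \ref{oper} controls the effect of the others. This leads to a law of large numbers for gradients in Section \ref{lln}, and to the main theorem in Section \ref{end}. Two appendices contain Gaussian estimates.

\section{Discussion}\label{disc}

\subsection{A comparison with the literature on component counts}

For spherical harmonics, Nazarov and Sodin proved a law of large numbers for $\cN_0$ \cite{NS09}, and the bound $\Var\cN_0\ge\ell^\sigma$ for some small $\sigma>0$ \cite{NS20}. Theorem \ref{nodal} gives $\Var\cN_0\ge c\ell^{1+\kappa}$ as a by-product. Variance bounds for the random plane wave are due to Beliaev, McAuley and Muirhead \cite{BMMf,BMMc}. The form \eqref{chaos2} of the second chaos of an invariant functional also appears in \cite{GKF}.

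Limit laws for component counts are known under fast decay of correlations \cite{BMMclt,McA} and for the lattice free field \cite{MM}. The correlations of $Z_\ell$ oscillate and decay like the inverse square root of the distance, so these results do not apply. We know of no limit law in the literature for the number of nodal domains of a monochromatic wave, or for its increments.

The behaviour of the count differs from that of the length. In \cite{MRW}, and in the long memory case of \cite{MRV}, one chaos carries the fluctuations. Here the fluctuations of $X_\ell$ come from chaoses of order about $\zeta^{-2}$.

\subsection{Sources of the method}

Lemma \ref{gradient} is a one-point version of the covariance formulas in \cite{BMR,BMMc}. The role of four-arm saddles was identified in \cite{BMMs}. They are shown there to be rare under decay and one-arm assumptions that do not cover monochromatic waves.

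Our four-arm bound uses the idea of \cite{NS20} that a small perturbation gives almost independent signs to well separated, almost singular saddles. We require this independence only along one cluster at a time. We then adapt the argument of Aizenman, Kesten and Newman \cite{AKN}, in a volume form close to that of Hutchcroft \cite{Hut}, through the decision tree inequality of O'Donnell and Servedio \cite{OS}. Section \ref{oper} uses an approximate version of Pisier's inequality for $p$-orthogonal sums \cite{Pis}.

\section{Proofs of the main results}

We work on the sphere $S$ of radius $R=\sqrt{\ell(\ell+1)}$, with distance $d$. Put $L=\log R$ and $d^*(x,y)=\min(d(x,y),d(x,-y))$. Let $\cH=\{h:\Delta h=-h\}$, with norm
\[
\|h\|^2=\frac{2\ell+1}{4\pi R^2}\int_Sh^2 .
\]
Its reproducing kernel is $k_y=P_\ell(\cos(d(y,\cdot)/R))$, and $Z_\ell(\cdot,t)$ becomes a standard Gaussian vector $f\in\cH$. Let $N(f)$ be the number of components of $\{f=u\}$. By B\'ezout's theorem, $N\le CR^2$ almost surely.

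A function is \emph{tame} if its $C^3$ norm is at most $L$. A standard Gaussian vector is tame outside a negligible event. We write $\varsigma_h(x)$ for the smallest modulus of an eigenvalue of $\nabla^2h(x)$. Finally, we fix an antipodally symmetric partition of $S$ into \emph{cells} $Q$ of diameter at most $1$, such that each unit ball meets $O(1)$ cells.

\subsection{The gradient of the count}\label{grad}

Let $\e$ lie between two fixed negative powers of $R$. Write $f=m+\e g$, where $m/\sqrt{1-\e^2}$ and $g$ are independent standard Gaussian vectors. Given $m$, the density of $(f(y),\nabla f(y))$ at $(u,0)$ is
\[
p_y=\frac1{\pi\e^3}\,\phi\Big(\frac{m(y)-u}\e\Big)e^{-|\nabla m(y)|^2/\e^2}.
\]
For a function or event $X$ depending on $y$ and the fields, define
\[
a[X](y)=p_y\,\E\big[X\,|\det\nabla^2f(y)|\ \big|\ m,\ f(y)=u,\ \nabla f(y)=0\big],\qquad \K[X]=\E\int_Sa[X],
\]
and let $a=a[1]$. By Lemma \ref{cov}, $a(y)$ is a function of the $2$-jet of $m$ at $y$.

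The law of $(y,f)$ under the Kac--Rice measure $\K$ does not depend on $\e$. Given $(y,f)$, the field $m$ has its usual conditional law $N((1-\e^2)f,\e^2(1-\e^2)I)$. The fields $f,m,g$ are tame outside a $\K$-negligible set. Given $f(y)=u$, the Hessian determinant converges in law and in moments to $(u^2-\xi)/4$, with $\xi$ standard exponential. Hence
\begin{equation}\label{mass}
\K[1]\sim R^2\Pi(u),\qquad \K[\operatorname{sign}\det\nabla^2f(y)]=R^2\big((u^2-1)\phi(u)+o(1)\big).
\end{equation}

By Lemma \ref{cov}(iii) and Bulinskaya's lemma, $\K$-almost everywhere the only singular points of $\{f=u\}$ are $y$ and, if $\mu=2$, its antipode. Define $\sigma=\sigma(y,f)\in[-1,1]$ by
\[
\mu\sigma=N(f+\eta k_y)-N(f-\eta k_y)\qquad\text{for small }\eta>0.
\]
For $r=o(R)$, let $\mathrm{Arm}_r$ be the event that $y$ is a saddle and none of the four half-branches of $\{f=u\}$ at $y$ returns to $y$ inside $B(y,r)$. Off this event, $\sigma$ is given by the following \emph{local rule}.
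\begin{itemize}
\item It equals $1$ at a maximum and $-1$ at a minimum.
\item At a saddle, the loop joins two adjacent half-branches. Then $\sigma=1$ if $f<u$ in the sector between them, and $\sigma=-1$ otherwise.
\end{itemize}
Indeed, raising $f$ joins the two half-branches that bound each negative sector, so in the first case it detaches the loop.

\begin{lemma}\label{gradient}
The function $\Psi(m)=\E[N(f)\mid m]$ has gradient $G(m)=\int_Sa[\sigma](y)\,k_y\,dy$.
\end{lemma}

\begin{proof}
Fix $m$ and $h\in\cH$. Almost surely the zeros of $(y,t)\mapsto(f+th-u,\nabla f+t\nabla h)(y)$ on $S\times[0,1]$ are non-degenerate. The Jacobian there has modulus $|h(y)\det\nabla^2(f+th)(y)|$. The difference $N(f+h)-N(f)$ is the sum of $\sigma(y,f+th)\operatorname{sign}h(y)$ over these zeros. The weighted Kac--Rice formula \cite[Chapter 6]{AW} gives
\[
\Psi(m+h)-\Psi(m)=\int_0^1\langle G(m+th),h\rangle\,dt,
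\]
and $G$ is continuous.
\end{proof}

Write $N[2]=b(\|f\|^2-2\ell-1)$. Then $G[0]=0$ and $G[1]=2bm$, while
\[
\E\langle G,m\rangle=\K[\sigma m(y)]=(1-\e^2)u\,\K[\sigma].
\]
Therefore $\alpha_\ell(u)=u\K[\sigma]/\ell^2$. Since $\Delta f=-f$, extrema at positive levels are maxima and those at negative levels are minima. So $u\sigma\ge|u|\operatorname{sign}\det\nabla^2f(y)$, and \eqref{mass} proves \eqref{alpha}.

\begin{lemma}\label{dens}
\textup{(i)} For each cell $Q$ and each $p$, $\|\int_Qa\|_p\preceq1/\e$.

\textup{(ii)} $\E[a(y)|P|]\le C_q\|P\|_2$ for every polynomial $P$ of degree at most $q$ in variables jointly Gaussian with $m$. Hence $\|w_{\le q}\|_p\le C_{p,q}$ whenever $|w|\le a(y)$.

\textup{(iii)} Let $\e^{1/20}\le\lambda\le R^{-c}$. Suppose that $m$ is tame, $|m(x)-u|+|\nabla m(x)|\le L^3\e$ and $\varsigma_m(x)\ge\lambda/4$. Then
\[
\e\int_{B(x,\lambda^2)}a=\phi\Big(\frac{m(x)-u}\e\Big)+O(\e^{1/2}),
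\]
and the contribution from outside $B(x,\e^{0.9})$ is negligible.
\end{lemma}

\begin{proof}
(i) The determinant is a quadratic polynomial $D(z)$ in $z=g(y)$, and $\phi(z)|D(z)|\le C\int\phi|D|$. So $\e\int_Qa$ is at most $C$ times the conditional expectation, given $m$, of the number of critical points of $f$ in $Q$. Apply Lemma \ref{local}(ii).

(ii) Take $g$ independent of the variables of $P$. By Cauchy--Schwarz it suffices to bound $\E[P^2\mid f(y),\nabla f(y)]$ at $(u,0)$. This is a non-negative polynomial of degree at most $2q$ in three variables, so its value there is at most $C_q$ times its mean. The second claim follows by duality and hypercontractivity.

(iii) Outside $B(x,\e^{0.9})$ we have $|\nabla m|\ge c\e^{0.95}$, so $p_y$ is negligible. Inside, $m$ varies by $O(L\e^{1.8})$. The map $y\mapsto\nabla m(y)$ is injective there, and its image contains a disc of radius $c\e^{0.95}$ about $0$. Its Jacobian equals the conditional mean of $|\det\nabla^2f(y)|$ up to a factor $1+O(\e^{1/2})$. Now change variables.
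\end{proof}

\subsection{Four-arm saddles}\label{arms}

\begin{proposition}\label{fourarm}
Let $r=R^\gamma$ with $\gamma\in(0,1)$ fixed. Then $\K[\mathrm{Arm}_r]\preceq R^2r^{-1/2000}$.
\end{proposition}

\begin{proof}
In this proof the singular point is called $x_0$. By isotropy we may restrict it to the cap $\{x_3\ge0.9R\}$.

\medskip\emph{Step 1: two clusters and a noise level.} To remove the antipodal symmetry, let
\begin{equation}\label{theta}
\Theta(x)=u+R\,(3/4-x_3/R)_+^4,\qquad F=f-\Theta .
\end{equation}
Then $F=f-u$ on $B(x_0,r)$, and almost everywhere $x_0$ is the only singular zero of $F$. By the Jordan curve theorem, either the two positive sectors at $x_0$ lie in distinct components $C_1,C_2$ of $\{F>0\}$, or the same holds for $-F$. The two cases have the same proof, so we treat the first. On $\mathrm{Arm}_r$, both components have diameter at least $r$.

For $\delta\in(0,1)$ define
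\[
\omega^F_\delta(z)=\sup_x\frac{\delta\,e^{-d(x,z)}}{\delta+\min(1,|F(x)|+|\nabla F(x)|^2)},\qquad W^F_\delta(C)=\int_{d(z,C)\le1}\omega^F_\delta(z)\,dz,
\]
and put $V=\delta^{-1/100}$. We have $\delta/2\le\omega_\delta^F\le1$ and $\omega^F_{\delta}\le2\omega^F_{\delta/2}$. The inequality $\min_iW^F_\delta(C_i)\ge V$ holds for $\delta\asymp r^{-1/2}$ and fails for $\delta<cR^{-200}$. At the smallest dyadic $\delta$ for which it holds we have, after relabelling,
\begin{equation}\label{Adelta}
V\le W^F_\delta(C_1)\le4V,\qquad W^F_\delta(C_2)\ge V .
\end{equation}
Call this event $\mathcal A_\delta$. It suffices to prove that $\K[\mathcal A_\delta]\preceq R^2V^{-0.1}$ for $cR^{-200}\le\delta\le r^{-1/2}$.

Fix such a $\delta$. Write $f=m+\delta g$ with $m,g$ tame, and set $M=m-\Theta$.

\medskip\emph{Step 2: a discrete model determined by $m$.} Put $\Lambda=L^2\delta$, $\lambda=\delta^{1/20}$ and $D=\delta^{-1/4}$. Call $x$ \emph{almost singular} if $|M(x)|\le\Lambda$ and $|\nabla M(x)|\le\Lambda$. Such points lie in $\{x_3>R/2\}$, where $d^*\ge d/2$. An almost singular point $x$ is \emph{bad} if $\varsigma_M(x)\le\lambda$, or if there is another almost singular point at a distance in $[\lambda^2,D]$. Let $\cB$ be the set of bad points and $\cB^t$ its $t$-neighbourhood. Lemma \ref{local}(i) gives
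\begin{equation}\label{bad}
\E\,\mathrm{Area}(\cB^{30})\preceq R^2\delta^{1.05}.
\end{equation}

By the inverse function theorem, each almost singular point outside $\cB^{1/2}$ lies within $\delta^{0.9}$ of a critical point $y$ of $M$ with $\varsigma_M(y)\ge\lambda/2$. We call these critical points \emph{sites}. They are at distance at least $D/2$ from each other and from $\cB$. If $\|h\|_{C^1}\le\Lambda$, then
\begin{equation}\label{osc}
M+h\ \text{ varies by less than }\delta^{3/2}\text{ on }B(y,\delta^{0.9}).
\end{equation}
Let $\cY$ be the set of sites with $|M(y)|\le2L\delta$. Then $\E|\cY|\preceq\delta R^2$.

For $y\in\cY$, choose a bump $0\le b_y\le1$ with bounded derivatives, equal to $1$ on $B(y,1/20)$ and supported in the closed disc $\Delta_y$ of radius $1/10$ about $y$. For $s\in\{\pm1\}^{\cY}$ put
\[
F_s=M+3L\delta\sum_{y\in\cY}s_yb_y .
\]
Let $\Omega=\{d(\cdot,\cB)\ge10\}$, and let $U_z(s)$ be the component of $z$ in $\{F_s\ge0\}\cap\Omega$. It is increasing in $s$.

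Let $\nu_0$ be area on $\{M\ge0\}$ plus length on $\{M=0\}$, both restricted to the complement of the discs $\Delta_y$, and let $\nu=\omega^M_\delta\nu_0$. These measures do not depend on $s$. By Lemma \ref{local}(ii) we may assume that every unit ball has $\nu_0$-mass at most $V^{0.01}$. Summing Lemma \ref{local}(i) over dyadic $t$ gives $\E\,\omega^M_\delta\preceq\delta$. H\"older's inequality then yields
\begin{equation}\label{nu}
\E\,\nu(S)\preceq\delta R^2 .
\end{equation}
Suppose that $x\in U=U_z(s)$ and $U\not\subset B(x,1)$, and that either $B(x,1)\subset\Omega$ or $U$ misses $\partial\Omega$. Then
\begin{equation}\label{circ}
\nu_0(U\cap B(x,1))\ge c .
\end{equation}
Indeed, each circle about $x$ of radius in $(1/2,1)$ that avoids the discs either lies in $U$ or contains a zero of $M$ belonging to $U$.

Define the increasing function
\[
\Phi_z(s)=\begin{cases}V^{1.1}&\text{if }U_z(s)\text{ meets }\partial\Omega,\\ \min\big(\nu(U_z(s)),V^{1.1}\big)&\text{otherwise.}\end{cases}
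\]
Explore $U_z(s)$ from $z$, revealing $s_y$ whenever $\Delta_y$ is touched, and stop after $J=\lceil V^{1.2}\rceil$ queries. Near each point of $\cY$ we have $\omega_\delta^M\ge c/L$. By \eqref{circ}, touching $J$ discs therefore forces $\nu(U_z)\ge cJ/L>V^{1.1}$. So this exploration always determines $\Phi_z$.

If $y\in\cY$ is a saddle, let $z_1,z_2$ be the two points at distance $\lambda^2$ from $y$ along the positive eigendirection. Then $M(z_i)\ge c\lambda^5\gg\Lambda$, and the segment between them lies in $\{F_s>0\}$ when $s_y=1$. Set $s_y=-1$, write $U_i=U_{z_i}(s)$, and define two events, allowing either labelling of $z_1,z_2$:
\begin{align*}
\cE_y&=\{U_1\ne U_2,\ \ V^{0.9}\le\Phi_{z_1}\le V^{1.1}/2,\ \ \Phi_{z_2}\ge V^{0.9}\},\\
\cE_y'&=\{U_1\text{ meets }\partial\Omega\text{ and touches fewer than }J\text{ discs}\}.
\end{align*}
They do not depend on $s_y$, and they are decided by at most $2J$ queries. If $y$ is not a saddle, we take them to be empty.

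\medskip\emph{Step 3: comparison of the geometry.} By Lemma \ref{dens}(i) and \eqref{bad}, we have $\K[x_0\in\cB^{1/2}]\preceq R^2\delta^{0.05}$. Otherwise $x_0$ lies within $\delta^{0.9}$ of a saddle $y\in\cY$, and we can label so that $z_i\in C_i$.

Put $s_y=-1$. For each other $y'\in\cY$, let $s_{y'}$ be the sign of $F$ at its unique critical point in $B(y',\delta^{0.9})$. We claim that $\mathcal A_\delta$ implies $s\in\cE_y\cup\cE_y'$.

A singular zero of any function within $\Lambda$ of $M$ in $C^1$ is almost singular. Hence adding $ts_{y'}b_{y'}$ to $F$, for $0<t\le L\delta$, leaves no singular zero in $\Delta_{y'}$, since it pushes the only relevant critical value away from $0$. For $y'\ne y$, the positive set thus changes by an isotopy supported in $\Delta_{y'}$.

At $y$ itself, any path in $\{F>0\}$ survives for small $t$, and no change of topology occurs afterwards. So the components $C_i^-$ of $\{F-L\delta b_y>0\}$ containing $z_i$ satisfy
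\[
C_i\setminus\Delta_y\subset C_i^-\subset C_i .
\]

Let $\chi$ be a smooth cutoff with bounded gradient, equal to $0$ on $\cB^1$ and to $1$ outside $\cB^2$. Let $F^t$ be the linear interpolation between $F_s$ and
\[
M+\delta\chi g+L\delta\sum_{y'\in\cY}s_{y'}b_{y'} .
\]
Then $\|F^t-M\|_{C^1}\le\Lambda/10$, $F^t=M$ on $\cB^1$, and $|F^t|\ge L\delta/2$ at every site. By \eqref{osc}, no zero of $F^t$ outside $\cB^{1/2}$ is almost singular, so $|\nabla F^t|>0.9\Lambda$ at such zeros. The vector field $-\partial_tF^t\,\nabla F^t/|\nabla F^t|^2$, cut off where $|\nabla F^t|\le\Lambda/2$, transports the zero set and has speed at most $2/5$.

All these functions are positive at $z_1$ and $z_2$. Composing the isotopies gives a homeomorphism that moves points by less than $1$ and maps $U_i$ into $\overline{C_i^-}$. It maps $U_i$ onto $\overline{C_i^-}$ if $U_i$ misses $\partial\Omega$. In particular $U_1\ne U_2$.

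The weights $\omega^F_\delta$ and $\omega^M_\delta$ agree up to a factor $CL$, and each varies by a bounded factor on unit balls. So \eqref{Adelta} gives $\nu(U_1)\le CLV^{1.01}\le V^{1.1}/2$, and $U_1$ touches fewer than $J$ discs. If $U_i$ misses $\partial\Omega$, then \eqref{Adelta} and \eqref{circ} give $\nu(U_i)\ge cV/L\ge V^{0.9}$. This proves the claim.

\medskip\emph{Step 4: comparison of the laws.} Let $\mathbf P$ be the law of $s_{y'}=\operatorname{sign}(M(y')+\delta\xi_{y'})$, where the $\xi_{y'}$ are independent standard Gaussians.

Fix $m$ and an almost singular point $x_0$ near $y$, and condition on $f(x_0)=u$, $\nabla f(x_0)=0$. By Lemma \ref{cov}(i), the values of $g$ at any $j\le2J$ other sites have means $O(L^2D^{-1/2})$ and covariance $I+O(D^{-1/2})$ entrywise. Since $J^2L^3D^{-1/2}\to0$, their density on $[-L,L]^j$ is at most twice the standard one.

Run the explorations with the signs of $F(y')$, and apply this bound to each leaf of the decision tree. By \eqref{osc}, these signs agree with those of Step 3 unless a queried site has $|F(y')|\le\delta^{3/2}$. By the same leafwise bound, this has probability $O(J\delta^{1/2})$. Also, for tame $g$, the weight $|\det\nabla^2f(x_0)|$ is at most twice its conditional mean.

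We integrate over $x_0$ using Lemma \ref{dens}(iii). With $\phi_y=\phi(M(y)/\delta)$, we obtain
\begin{equation}\label{red}
\K[\mathcal A_\delta]\preceq R^2\delta^{0.05}+\delta^{-1}\,\E\sum_{y\in\cY}\phi_y\,\mathbf P(\cE_y\cup\cE_y').
\end{equation}

\medskip\emph{Step 5: counting in the independent model.} A component of $\{F_s\ge0\}\cap\Omega$ that meets both $\partial\Omega$ and a disc has $\nu_0$-mass at least $c$ in $\cB^{20}$, by \eqref{circ}. Moreover $\phi_y\le CL\,\mathbf P(s_y=-1)$, because $|M(y)|\le2L\delta$. Hence
\[
\sum_y\phi_y\mathbf P(\cE'_y)\le CLJ\,\nu_0(\cB^{20})\le CLJV^{0.01}\mathrm{Area}(\cB^{30}).
\]
By \eqref{bad}, the contribution of this term to \eqref{red} is $\preceq R^2\delta^{0.03}$.

Let $\partial_y\Phi_z\ge0$ be the change in $\Phi_z$ when $s_y$ goes from $-1$ to $1$. Given the exploration from $z$, the unqueried $\xi_y$ are centered. The sum of the queried ones is a martingale with at most $J$ steps. Therefore
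\[
\sum_y\phi_y\,\mathbf E[\partial_y\Phi_z]=\mathbf E\Big[\Phi_z\sum_y\xi_y\Big]=\mathbf E\Big[\Phi_z\sum_{y\text{ queried}}\xi_y\Big]\le V^{1.1}\sqrt J .
\]
On $\cE_y$, raising $s_y$ joins $U_1$ to $U_2$. So $\partial_y\Phi_z\ge V^{0.9}$ for all $z\in U_1$, and $\nu(U_1)\ge V^{0.9}$. Integrating over $z\in\Omega$ with respect to $\nu$ gives
\[
\sum_y\phi_y\mathbf P(\cE_y)\le CV^{-0.1}\nu(S).
\]
Now \eqref{nu} and \eqref{red} complete the proof.
\end{proof}

\subsection{The Kac--Rice operator}\label{oper}

For a function $b$ on $S$, let $T_b=\int b(y)\,k_y\otimes k_y\,dy$. Thus $\langle T_bh,h\rangle=\int bh^2$. Interior elliptic estimates give $\sum_Q\sup_Qh^2\le CR\|h\|^2$, and so
\begin{equation}\label{crude}
\|T_b\|\le CR\max_Q\int_Q|b| .
\end{equation}
For $b=a$ this bound has order $R/\e$. The next result improves it to the optimal order, up to a factor $R^{o(1)}$.

\begin{proposition}\label{rip}
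For every $p$, $(\E\|T_a\|^p)^{1/p}\preceq R+1/\e$.
\end{proposition}

\begin{proof}
Fix a large even $p$ and a small $\gamma>0$. Let $r=R^\gamma$ and $D=r^{20}$, and denote the left-hand side by $t$. Put $b=a_{>q}$, with $q$ chosen below, and $A=\max_Q\int_Q|b|$. By Lemma \ref{dens} and \eqref{crude}, in every $L^p$ we have $A\preceq1/\e$ and $\|T_{|a_{\le q}|}\|\preceq R$.

Split the cells into $O(D^2)$ classes, each $D$-separated for $d^*$. Within one class, let $T_Q=T_{b1_Q}$ and $\Sigma=\sum T_Q$. By \eqref{geb}, if $q$ is large enough in terms of $p$ and $\gamma$, then
\[
\sum_{Q_1,\dots,Q_p\text{ distinct}}\big|\E\tr(T_{Q_1}\cdots T_{Q_p})\big|\le1 .
\]
Give the cells independent uniform colours $c_Q\in\{1,\dots,p\}$, and put
\[
\Xi_j=\sum_Q(p1_{\{c_Q=j\}}-1)T_Q .
\]
The product $\prod_j(\Sigma+\Xi_j)$ involves only distinct cells, so its expected trace has modulus at most $1$.

Let $x$ and $z$ be the norms of $\Sigma$ and $\Xi_1$ for $(\E\tr|\cdot|^p)^{1/p}$. Expanding the product and applying H\"older's inequality gives $x^p\le1+(x+z)^p-x^p$. Hence $x\le2+4pz$.

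By symmetrization and the non-commutative Khintchine inequality \cite{LP},
\[
z^p\le C_p\,\E\tr\Big(\sum_QT_Q^2\Big)^{p/2}.
\]
Cauchy--Schwarz gives $\|T_Qh\|^2\le A\int_Q|b|h^2$. Thus $\sum T_Q^2\le A(T_a+T_{|a_{\le q}|})$. Summing over the classes, we get
\[
t\preceq R+D^2R^{1/p}\big((t+R)/\e\big)^{1/2}.
\]
Therefore $t\preceq R+D^4R^{2/p}/\e$. Since $\gamma$ and $1/p$ are arbitrarily small, the result follows.
\end{proof}

\subsection{A law of large numbers for gradients}\label{lln}

Let $\widetilde N=N-N[2]$. The gradient of $\E[\widetilde N(f)\mid m]$ is $\widetilde G=G_{>1}$. Let $m'=\varrho m+\sqrt{1-\varrho^2}\,m''$, where $m''$ is an independent copy of $m$, and put $\beta^2=\E(m(y)-m'(y))^2$. A prime marks quantities computed from $m'$.

\begin{proposition}\label{key}
Uniformly for $R^{-5}\le\e\le R^{-1+2\kappa}$, we have $\E\|\widetilde G\|^2\le CR^2/\e$. If in addition $\e R^2\to\infty$ and $\beta=O(\e)$, then
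\[
\E\left|\langle\widetilde G,\widetilde G'\rangle-\frac{\mu\,\Pi(u)R^2}{\sqrt{2\pi(2\e^2+\beta^2)}}\right|=o(R^2/\e).
\]
\end{proposition}

\begin{proof}
Put $r=R^{1/1000}$, $D=r^{20}$, $\lambda=1/r$ and $\theta=R^{-1/2}$.

\medskip\emph{Step 1: local signs.} Call $(y_0,f_0)$ \emph{stable} if the following hold:
\begin{itemize}
\item $f_0\in\cH$ is tame, and $y_0$ is a singular point of $\{f_0=u\}$ with $\varsigma_{f_0}(y_0)\ge\lambda$;
\item $\mathrm{Arm}_r$ fails;
\item $|f_0-u|+|\nabla f_0|\ge R^{-1/4}$ on $B(y_0,r+2)\setminus B(y_0,\lambda^2)$.
\end{itemize}
The local rule assigns a sign to each stable pair.

Under $\K$, the last condition fails on a set of mass $\preceq R^{2-1/4}r^2\lambda^{-10}$. Indeed, its failure produces a disc of radius $R^{-1/4}$ on which $|f-u|+|\nabla f|\preceq R^{-1/4}$, and the conditional density of the $1$-jet there is $O(\lambda^{-10})$ by Lemma \ref{cov}(iii). The Hessian condition fails on a set of mass $\preceq\lambda R^2$. So Proposition \ref{fourarm} shows that unstable pairs have mass $\preceq R^{2-5\kappa}$.

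Consider two stable pairs whose points are within $3\theta$, and whose functions are within $3\theta$ in $C^2(B(y_0,r+2))$. They have the same sign. To see this, rotate one of them so that the singular points coincide, and interpolate linearly. The common point remains non-degenerate and is the only singular point in $B(y_0,r+1)$. Outside $B(y_0,\lambda^2)$, the level set moves by $O(L\theta R^{1/4})$. So the extremum, or the loop and the sign of its sector, persists.

Let $\pi_Q$ be the projection of Lemma \ref{dec}. For $y\in Q$, define $\hat\sigma(y)$ to be the sign of any stable pair with
\[
d(y,y_0)<\theta,\qquad\|\pi_Qm-f_0\|_{C^2(B(y,r+3))}<\theta,
\]
and to be $0$ if there is none. If $(y,f)$ is stable and $m,g$ are tame, then $(y,f)$ is itself such a pair. Hence
\begin{equation}\label{err}
\K[\hat\sigma\ne\sigma\ \text{ or }\ \hat\sigma=0]\preceq R^{2-5\kappa}.
\end{equation}
Let $w=a\hat\sigma$ and $\widehat G=\int w(y)k_y\,dy$. By Cauchy--Schwarz,
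\[
\|G-\widehat G\|^2\le4\|T_a\|\int a[\hat\sigma\ne\sigma].
\]
Proposition \ref{rip} and \eqref{err} then give $\E\|G-\widehat G\|^2\preceq R^{2-3\kappa}/\e$.

\medskip\emph{Step 2: low chaoses.} For $y\in Q$, the variable $w(y)$ is attached to $Q$ in the sense of Appendix \ref{appA}. For fixed $j\ge2$, Lemma \ref{dens}(ii) and \eqref{geb0} give
\[
\E\|\widehat G[j]\|^2\le C_j\iint r^{16}(1+d^*(y,y'))^{-3/2}\,dy\,dy'\le C_jr^{16}R^{5/2}.
\]
Thus $\E\|\widetilde G-\widehat G_{>q}\|^2=o(R^2/\e)$ for each fixed $q$. It is enough to prove the proposition for
\[
\widehat G_{>q}=\sum_Qg_Q,\qquad g_Q=\int_Qw_{>q}(y)k_y\,dy .
\]
The covariance matrix of the $1$-jets of $m$ at $y$ and of $m'$ at $y'$ dominates $\varrho$ times its value for $m'=m$. So Lemma \ref{cov}(iii) gives
\begin{equation}\label{two}
\E[a(y)a'(y')]\preceq\max(1,d^*(y,y')^{-5}).
\end{equation}

\medskip\emph{Step 3: distant cells.} Keep each cell independently with probability $D^{-2}$, and then delete those within $d^*$-distance $D$ of another kept cell. Any two cells at distance greater than $D$ both survive with probability at least $cD^{-4}$. Hence the sum of $\langle g_Q,g'_{Q'}\rangle$ over such pairs is an average of sums over pairs from a $D$-separated family, with weights $O(D^4)$.

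Expand the second moment of one such sum. For $q$ large, the terms in which some cell occurs exactly once contribute $O(1)$ in total, by \eqref{geb}. The remaining terms contribute at most $CD^8\sum\E\langle g_Q,g'_{Q'}\rangle^2$.

With $A_Q=\int_Q(a+|w_{\le q}|)$, we have
\[
|\langle g_Q,g'_{Q'}\rangle|\le Cd^*(Q,Q')^{-1/2}A_QA'_{Q'} .
\]
Lemma \ref{dens} and \eqref{two} give $\E[A_QA'_{Q'}]\preceq1$, and then $\E[(A_QA'_{Q'})^2]\preceq\e^{-2}$. So the distant pairs contribute $\preceq D^4R^{3/2}/\e=o(R^2/\e)$ in $L^2$.

\medskip\emph{Step 4: nearby cells.} In the remaining pairs we may replace $w_{>q}$ by $w$, at a cost $O(R^2D^2)$ in $L^1$, by Lemma \ref{dens}(ii). By \eqref{two}, the points with $d^*(y,y')\ge\lambda^2$ then contribute $\preceq R^2D^2r^{10}$. Both errors are $o(R^2/\e)$.

If $\mu=2$, then $w(-y)k_{-y}=w(y)k_y$. If $\mu=1$, then $m'$ is close to $-u\ne u$ near $-y$ whenever $a(y)$ is not negligible. In both cases, up to a negligible error, what remains is
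\[
\mu\int_Sw(y)\int_{B(y,\lambda^2)}w'(y')k_y(y')\,dy'\,dy .
\]
We may assume that $m,m'$ are tame and $\|m-m'\|_{C^3}\le CL\e$. We may also restrict to points $y$ with $\hat\sigma(y)\ne0$ and $|m(y)-u|+|\nabla m(y)|\le L\e$. Lemma \ref{dens}(iii) then applies to $m'$ at $y$.

On $B(y,\e^{0.9})$ we have $k_y=1+o(1)$, and $\hat\sigma'\in\{\hat\sigma(y),0\}$ by Step 1. The points with $\hat\sigma'=0$ cost $\preceq R^{2-5\kappa}/\e$, by \eqref{err} and Lemma \ref{dens}(i). So, up to $o(R^2/\e)$ in $L^1$,
\[
\langle\widehat G_{>q},\widehat G'_{>q}\rangle=\mu I,\qquad I=\frac1\e\int_Sa(y)|\hat\sigma(y)|\,\phi\Big(\frac{m'(y)-u}\e\Big)\,dy .
\]
Under $\K$ and given $f$, the variable $m'(y)$ is Gaussian with mean $u+O(\e^2)$ and variance $(1+o(1))(\e^2+\beta^2)$. By \eqref{mass} and \eqref{err},
\[
\E I\sim\frac{\Pi(u)R^2}{\sqrt{2\pi(2\e^2+\beta^2)}} .
\]
Taking $m'=m$ proves the first assertion.

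For the second, write $\E I^2$, restricted to tame $m$, as a double integral, and split it into three ranges.
\begin{itemize}
\item Pairs with $d^*<\lambda^2$ contribute $O(R^2\e^{-3})$, by Lemma \ref{dens}(iii).
\item Pairs with $\lambda^2\le d^*\le D$ contribute $\preceq R^2D^2r^{10}\e^{-2}$, by \eqref{two}.
\item For $d^*>D$, bound $|\hat\sigma|$ by $1$ and represent the two factors $a$ using independent copies of $g$. At each point, the $2$-jet of $f$ and $(m'-f)/\e$ form a uniformly non-degenerate Gaussian vector. The cross-covariances tend to zero, so these pairs contribute at most $(1+o(1))(\E I)^2$.
\end{itemize}
When $\e R^2\to\infty$, the first two contributions are $o((\E I)^2)$. Hence $I/\E I\to1$ in $L^2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{end}

Fix times $t_i$ and real numbers $c_i$ with $\sum c_i=0$. Put $\rho_{ij}=\rho(\tau_\ell(t_i-t_j))$. Let $W^i_s$, $0\le s\le1$, be standard $\cH$-valued Brownian motions with correlations $\rho_{ij}$, generating a filtration $\mathcal F_s$. Then $(W_1^i)_i$ has the law of $(Z_\ell(\cdot,\tau_\ell t_i))_i$. Consider the martingale
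\[
\mathcal M_s=\E\Big[\sum_ic_i\widetilde N(W_1^i)\ \Big|\ \mathcal F_s\Big].
\]
By It\^o's formula, with $\widetilde G$ taken at $\e^2=1-s$,
\[
d\langle\mathcal M\rangle_s=\sum_{i,j}c_ic_j\rho_{ij}\,\langle\widetilde G(W^i_s),\widetilde G(W^j_s)\rangle\,ds .
\]
Fix a large $A$, and set $s_0=1-A\zeta^2$ and $s_1=1-\zeta^2/A$.

\medskip\emph{The interval $[0,s_0]$.} For standard Gaussian vectors $\xi,\xi'$ with correlation $\varrho\ge0$, the chaos expansion gives
\[
\E(\psi(\xi)-\psi(\xi'))^2\le2(1-\varrho)\,\E\|\nabla\psi(\xi)\|^2 .
\]
Since $\sum c_i=0$, Proposition \ref{key} yields $\E\mathcal M_{s_0}^2\le CR^2\zeta/\sqrt A$.

\medskip\emph{The interval $[s_1,1]$.} By Proposition \ref{key}, the part with $1-s\ge R^{-10}$ contributes variance at most $CR^2\zeta/\sqrt A$. For the rest, take $\e=R^{-5}$ and an independent copy $g'$ of $g$. By the Kac--Rice formula, the path $m+\e(g\cos t+g'\sin t)$, $0\le t\le\pi/2$, has $O(\e R^2)$ singular level sets on average. Since $N\le CR^2$,
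\[
\E\big(N(m+\e g)-N(m+\e g')\big)^2\le CR^4\e=o(1).
\]
The same holds for $N[2]$ by \eqref{chaos2}. So this part contributes $o(1)$.

\medskip\emph{The interval $[s_0,s_1]$.} Here $\e\asymp\zeta$, and for the pair $i,j$ we have $\beta^2\sim\zeta^2|t_i-t_j|^{2H}$. Proposition \ref{key} gives, in $L^1$,
\[
\frac{\langle\mathcal M\rangle_{s_1}-\langle\mathcal M\rangle_{s_0}}{v(u)\ell^2\zeta}\ \longrightarrow\ V_A=\frac12\int_{1/A}^A\sum_{i,j}\frac{c_ic_j\,dx}{\sqrt{2x+|t_i-t_j|^{2H}}}.
\]
Stop the normalized martingale when its bracket on this interval exceeds $V_A+1$, and use its stochastic exponential. This shows that the conditional characteristic function of the normalized increment, given $\mathcal F_{s_0}$, converges in probability to that of $N(0,V_A)$. As $A\to\infty$,
\[
V_A\longrightarrow-\frac12\sum_{i,j}c_ic_j|t_i-t_j|^H=\Var\Big(\sum_ic_i\mathbf B^{H/2}(t_i)\Big).
\]
Letting $\ell\to\infty$ and then $A\to\infty$ proves the convergence of $X_\ell$ and of its covariances.

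If $P$ is a standardized polynomial of degree $q$ in the $W^i_1$, then
\[
\E\big(P-\E[P\mid\mathcal F_{s_0}]\big)^2\le q(1-s_0)\to0 .
\]
So $P$ is asymptotically independent of, and uncorrelated with, $X_\ell$. This applies in particular to $Y_\ell$.

Finally, $Y_\ell$ is a normalized sum of $2\ell+1$ independent, identically distributed processes in the second chaos, and
\[
\E\big(Y_\ell(t_i)-Y_\ell(t_j)\big)^2=\frac{1-\rho_{ij}^2}{\zeta^2}\longrightarrow|t_i-t_j|^{2H}.
\]
Hypercontractivity and Lyapunov's theorem give $Y_\ell\to\mathbf B^H$. \qed

\appendix

\section{Covariance structure}\label{appA}

\begin{lemma}\label{cov}
\textup{(i)} Covariances between derivatives of bounded order of $f$ at $x$ and at $y$ are $O((1+d^*(x,y))^{-1/2})$.

\textup{(ii)} The $2$-jet of $f$ at a point consists of five independent variables: the value, the two components of the gradient, and the two entries of the traceless Hessian. Their variances are $1,\frac12,\frac12,\frac18+o(1),\frac18+o(1)$. The trace of the Hessian is $-f$.

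\textup{(iii)} The covariance matrix of the $1$-jets at $x$ and $y$ has determinant at least $c\min(1,d^*(x,y))^{10}$.
\end{lemma}

\begin{proof}
Part (i) follows from Bernstein's bound $|P_\ell(\cos\vartheta)|\le(\ell\sin\vartheta)^{-1/2}$ and interior estimates for $\Delta h=-h$. Part (ii) follows from isotropy and the values of $P_\ell'(1)$ and $P_\ell''(1)$.

For (iii), large $d^*$ is covered by (i). By symmetry we may then assume that $d=d(x,y)$ is bounded. Along the geodesic through $x$ and $y$, the field and its normal derivative are independent stationary processes. Their covariances converge locally uniformly, with derivatives, to $J_0(s)$ and $J_1(s)/s$, which have spectral densities.

Consider the divided differences of the first process at $x,x,y,y$ and of the second at $x,y$. These six variables are therefore uniformly non-degenerate, down to $d=0$. The linear map from them to the two jets has determinant $\pm d^5$.
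\end{proof}

Mark a point $y_Q$ in each cell, with $y_{-Q}=-y_Q$, and measure distances between cells by these points. Let $r=R^\gamma$ with $0<\gamma\le10^{-3}$. Let $\pi_Q$ be the orthogonal projection onto the span of the harmonics of angular order $j\le4r$ about $y_Q$.

\begin{lemma}\label{dec}
For $h\in\cH$,
\[
\|h-\pi_Qh\|_{C^3(B(y_Q,r+5))}\le e^{-r}\|h\|,\qquad\|\pi_Q\pi_{Q'}\|\le Cr^8(1+d^*(Q,Q'))^{-1/2}.
\]
\end{lemma}

\begin{proof}
Since $|P_\ell^{(j)}|\le P_\ell^{(j)}(1)$, a unit harmonic of order $j$ is bounded by $\sqrt2\,r^j/j!$ on $B(y_Q,2r)$. Summing over $j>4r$ and using interior estimates gives the first bound.

For $j\le4r$, let $\psi(s)$ be the radial factor multiplied by $\sqrt{R\sin(s/R)}$. It solves
\[
\psi''+(1+q_j)\psi=0,\qquad q_j(s)=\frac1{4R^2}-\frac{j^2-1/4}{R^2\sin^2(s/R)} .
\]
On $[r^2,\pi R/2]$ we have $|q_j|\le1$ and $\int|q_j|\le C$. So $\psi^2+\psi'^2$ varies by a bounded factor there. For $B=B(y_Q,2r^2)$, each such harmonic therefore satisfies
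\[
\int_Bh^2\ge c\,\frac{r^2}R\int_Sh^2\ge\|h\|^2 .
\]
These harmonics are eigenvectors of $T_{1_B}$. Hence every unit vector in the range of $\pi_Q$ has the form $\int_Bh_1(x)k_x\,dx$ with $|h_1|\le\|h_1\|\le1$. Lemma \ref{cov}(i) gives the second bound when $d^*\ge10r^2$, and otherwise it is trivial.
\end{proof}

Call a random variable \emph{attached} to $Q$ if it differs negligibly from a function of $(\pi_Qm,\pi_Qm'')$. By Lemma \ref{dec}, $a(y)$ and $a'(y)$ are attached to $Q$ for $y\in Q$. The chaotic components of an attached variable are attached.

Conditional expectation between two Gaussian subspaces acts on the $j$-th chaos as the $j$-th tensor power of the projection between them \cite[Chapter 4]{Jan}. So if $X$ and $X'$ are attached to $Q$ and $Q'$, then, up to a negligible error,
\begin{equation}\label{geb0}
|\E[X[j]X'[j]]|\le\|\pi_Q\pi_{Q'}\|^j\,\|X[j]\|_2\|X'[j]\|_2 .
\end{equation}
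Suppose next that $Q,Q_1,\dots,Q_p$ are pairwise $r^{20}$-separated for $d^*$. Let $X$ be attached to $Q$, and let $Y$ be a product of boundedly many variables attached to the $Q_i$. The range of $\pi_Q$ has correlation at most $C_pr^{-2}$ with the sum of the other ranges. So, up to a negligible error,
\begin{equation}\label{geb}
|\E[X_{>q}Y]|\le(C_pr^{-2})^q\|X\|_2\|Y\|_2 .
\end{equation}

\section{Local estimates}

\begin{lemma}\label{local}
Let $M=m-\Theta$ with $\Theta$ as in \eqref{theta}, and let $B$ be a unit ball.

\textup{(i)} Let $R^{-C}\le t\le1$. The probability that $B$ contains a point $x$ with $|M(x)|+|\nabla M(x)|^2\le t$ is $\preceq t$. Let also $10\sqrt t\le\lambda^2\le1$. If we require in addition that $\varsigma_M(x)\le\lambda$, the bound becomes $\preceq t\lambda$. If we require instead a second such point at $d^*$-distance in $[\lambda^2,D]$, it becomes $\preceq t^2(D^2+\lambda^{-10})$.

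\textup{(ii)} The number of critical points of $f$ in $B$, and the length of $\{M=0\}\cap B$, are $\preceq1$ in every $L^p$.
\end{lemma}

\begin{proof}
(i) The first three derivatives of $\Theta$ are bounded. So for tame $m$ we have $|M|\preceq t$ and $|\nabla M|\preceq\sqrt t$ on $B(x,\sqrt t)$. In the second case we also have $\varsigma_M\preceq\lambda$ there. By Lemma \ref{cov}(ii), these conditions hold at a fixed point with probability $\preceq t^2$ and $\preceq t^2\lambda$ respectively. Apply Markov's inequality to the area of the set where they hold. For the last bound, do the same with pairs of points, using Lemma \ref{cov}(iii).

(ii) In normal coordinates, $f$ extends holomorphically to a polydisc of any fixed radius. It is bounded there by $C\|f\|$, because $P_\ell(1+O(R^{-2}))=O(1)$.

Fix $A$ and let $t=R^{-A}$. The argument of (i), with discs of radius $t$, shows that outside an event of probability $\preceq t$ all critical points in $B$ have $\varsigma_f\ge t$. A Taylor polynomial of degree $C_AL$ approximates $f$ within $t^3$ in $C^2$. It has a distinct non-degenerate critical point near each critical point of $f$ in $B$. By B\'ezout's theorem there are at most $C_AL^2$ of them. The count is $O(R^2)$ almost surely and $A$ is arbitrary, so the first claim follows.

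The set $\{M=0\}$ lies in the union of the zero sets of the two analytic functions
\[
M_1=m-u,\qquad M_2=m-u-R(3/4-x_3/R)^4 .
\]
By Jensen's formula, $M_i$ has at most $C\log\big(C(R+\|m\|)/|M_i(x)|\big)$ zeros on a unit geodesic arc centered at $x$. This is $O(L)$ in every $L^p$, since $M_i(x)$ has a bounded density. Crofton's formula gives the second claim.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AKN} M. Aizenman, H. Kesten, C. M. Newman, Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation, \emph{Comm. Math. Phys.} 111 (1987).
\bibitem{AW} J.-M. Aza\"is, M. Wschebor, \emph{Level Sets and Extrema of Random Processes and Fields}, Wiley, 2009.
\bibitem{BMMs} D. Beliaev, M. McAuley, S. Muirhead, Smoothness and monotonicity of the excursion set density of planar Gaussian fields, arXiv:1905.09759.
\bibitem{BMMf} D. Beliaev, M. McAuley, S. Muirhead, Fluctuations of the number of excursion sets of planar Gaussian fields, arXiv:1908.10708.
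\bibitem{BMMclt} D. Beliaev, M. McAuley, S. Muirhead, A central limit theorem for the number of excursion set components of Gaussian fields, arXiv:2205.09085.
\bibitem{BMMc} D. Beliaev, M. McAuley, S. Muirhead, A covariance formula for the number of excursion set components of Gaussian fields and applications, arXiv:2303.07823.
\bibitem{BMR} D. Beliaev, S. Muirhead, A. Rivera, A covariance formula for topological events of smooth Gaussian fields, \emph{Ann. Probab.} 48 (2020).
\bibitem{BS} E. Bogomolny, C. Schmit, Percolation model for nodal domains of chaotic wave functions, \emph{Phys. Rev. Lett.} 88 (2002).
\bibitem{CMW} V. Cammarota, D. Marinucci, I. Wigman, On the distribution of the critical values of random spherical harmonics, \emph{J. Geom. Anal.} 26 (2016).
\bibitem{Hut} T. Hutchcroft, Locality of the critical probability for transitive graphs of exponential growth, arXiv:1808.08940.
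\bibitem{Jan} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.
\bibitem{LP} F. Lust-Piquard, In\'egalit\'es de Khintchine dans $C_p$ $(1<p<\infty)$, \emph{C. R. Acad. Sci. Paris} 303 (1986).
\bibitem{MRV} D. Marinucci, M. Rossi, A. Vidotto, Fluctuations of level curves for time-dependent spherical random fields, arXiv:2207.13028.
\bibitem{MRW} D. Marinucci, M. Rossi, I. Wigman, The asymptotic equivalence of the sample trispectrum and the nodal length for random spherical harmonics, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 56 (2020).
\bibitem{McA} M. McAuley, Limit theorems for non-local functionals of smooth Gaussian fields via quasi-association, arXiv:2601.04002.
\bibitem{MM} M. McAuley, S. Muirhead, Limit theorems for the number of sign and level-set clusters of the Gaussian free field, arXiv:2501.14707.
\bibitem{NS09} F. Nazarov, M. Sodin, On the number of nodal domains of random spherical harmonics, \emph{Amer. J. Math.} 131 (2009).
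\bibitem{NS20} F. Nazarov, M. Sodin, Fluctuations in the number of nodal domains, arXiv:2006.07730.
\bibitem{OS} R. O'Donnell, R. Servedio, Learning monotone decision trees in polynomial time, \emph{SIAM J. Comput.} 37 (2007).
\bibitem{Pis} G. Pisier, An inequality for $p$-orthogonal sums in non-commutative $L_p$, \emph{Illinois J. Math.} 44 (2000).
\bibitem{GKF} \emph{Second-order Gaussian kinematic formulas for random eigenfunctions}, preprint, arXiv:2612.36792.
\bibitem{Wig} I. Wigman, Fluctuations of the nodal length of random spherical harmonics, \emph{Comm. Math. Phys.} 298 (2010).
\end{thebibliography}
\end{document}
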